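\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\s}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\mN}{\mathcal N}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\mB}{\mathcal B}
\newcommand{\bF}{\mathbf F}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{\textbf{KAM for the Kirchhoff equation\\ with random Sobolev data}}
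\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
Most small initial data of large, finite Sobolev regularity generate {\it global} solutions of the Kirchhoff string equation. These solutions are almost periodic in time and fill invariant tori of full dimension.

\tableofcontents

\section{Introduction and main results}

We establish global existence, for typical small Sobolev data, for the Kirchhoff equation
\begin{equation}\label{K}
u_{tt}-m\Big(\int_0^\pi u_x^2\,dx\Big)u_{xx}=0,\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
The function $m$ is real analytic near $0$ and satisfies
\begin{equation}\label{m}
m(0)=1,\qquad m'(0)\neq0 .
\end{equation}
Kirchhoff's model of a vibrating string is the case $m(\Sigma)=1+\Sigma$. Equation \eqref{K} is {\it quasi-linear}, it contains no external parameter, and it is {\it completely resonant}: its linear frequencies are the integers.

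Let $H^s$ be the space of series $\sum_{j\ge1}u_j\sin jx$ with $\sum j^{2s}u_j^2<\infty$. The Cauchy problem has a unique local solution in $H^s\times H^{s-1}$ for $s\ge3/2$, see \cite{AP}, whereas the energy controls only $H^1\times L^2$. Whether Sobolev or $C^\infty$ solutions are global is a long-standing question, raised in general form by Lions \cite{Li}. It is open even for small data.

Global existence was proved by Bernstein \cite{Be} for analytic data and by Nishihara \cite{Ni} for quasi-analytic data. It also holds for data with very large spectral gaps, see Manfrin \cite{Ma} and Ghisi-Gobbino \cite{GG}, for one special nonlinearity \cite{Poh}, and for small decaying data on the line, where waves disperse \cite{GH}. For small Sobolev data of size $\e$ on compact domains, the results known to us concern finite times. Baldi-Haus obtained the lifespan $\e^{-4}$ for all data \cite{BH1} and $\e^{-6}$ under nonresonance conditions \cite{BH2}. Liu-Xiang \cite{LX} reached $\e^{-r}$, with $r$ arbitrary, for most sufficiently regular data. Periodic and quasi-periodic solutions of the forced equation are constructed in \cite{Ba}, \cite{Mo}.

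To reach infinite times one needs invariant tori on which all the modes are excited. For NLS with an external potential, almost periodic solutions go back to P\"oschel \cite{Po} and Bourgain \cite{Bo}, with rapidly decaying amplitudes. Lacunary solutions of finite regularity are due to Biasco-Massetti-Procesi \cite{BMP}, and polynomially decaying amplitudes are discussed by Tong-Li \cite{TL}. Without external parameters, infinite dimensional tori for NLS were found by Bernier-Gr\'ebert-Robert \cite{BGR}, and full dimensional ones by Bernier-Procesi \cite{BP}. See also Wu-Yuan \cite{WY} for perturbed mKdV, Huang \cite{Hu} for generalized Benjamin-Ono equations, and \cite{CMP} for a forced quasi-linear Airy equation. None of these results applies to \eqref{K}.

We answer the global existence question for most small data. Let $g_j,g_j'$ be independent standard real Gaussian variables, and take
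\begin{equation}\label{data}
u(0,x)=\e\sum_{j\ge1}j^{-s}g_j\sin jx,\qquad u_t(0,x)=\e\sum_{j\ge1}j^{1-s}g'_j\sin jx .
\end{equation}
Almost surely, these data belong to $H^{s'}\times H^{s'-1}$ if and only if $s'<s-1/2$.

\begin{theorem}\label{thm:G}
There is an absolute constant $s_0$ with the following property. Assume \eqref{m}, let $s\ge s_0$ and $3/2\le s'<s-1/2$, and let $\e$ be small enough, depending on $m,s,s'$. With probability at least $1-\e^{1/1000}$, the solution of \eqref{K}, \eqref{data} is global and
$$
\sup_{t\in\R}\big(\|u(t)\|_{H^{s'}}+\|u_t(t)\|_{H^{s'-1}}\big)\le C(s,s')\,\e\,|\log\e|^{1/2}.
$$
Moreover $(u,u_t)(t)=\mathcal U(\om t)$, where the frequencies $\om=(\om_j)_{j\ge1}$ are rationally independent and $\mathcal U:(\R/2\pi\Z)^{\N}\to H^{s'}\times H^{s'-1}$ is continuous, for the product topology, and injective. In particular the solution is almost periodic in time.
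\end{theorem}

Theorem \ref{thm:G} follows from the more precise Theorem \ref{thm:main}. Some comments are in order.
\begin{enumerate}
\item To our knowledge, for Kirchhoff's nonlinearity no earlier global existence theorem applies to a set of data \eqref{data} of positive probability.
\item Theorem \ref{thm:main} holds for {\it every} choice of the initial phases. It therefore includes strings released from rest. It also shows that each linear action stays close to its initial value forever.
\item We say nothing about the exceptional data, so global existence for {\it all} Sobolev data remains open. The value of $s_0$ given by the proof is very large.
\end{enumerate}

The proof is organized as follows.
\\[1mm]
{\it Reparametrization of time and descent.}
The starting point is the method of Baldi-Berti-Montalto \cite{BBM} for quasi-linear KdV. One first makes the leading coefficient constant by changes of variables, including a reparametrization of time. One then lowers the order of the remainder, and only afterwards starts a KAM scheme, whose parameters come from a Birkhoff normal form. In \cite{BBM} this reduction acts on the linearized operator. In section \ref{sec:red} we perform it on the nonlinear equation, using the classical Liouville-Green approximation \cite{Ol}. The Hamiltonian structure is lost and reversibility replaces it, as in \cite{LX}.
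\\[1mm]
{\it Action-angle variables.}
As in \cite{Po}, \cite{BGR}, more and more modes receive action-angle variables while the domain shrinks (section \ref{sec:aa}). We treat many new modes at each step, which allows polynomial decay.
\\[1mm]
{\it Small divisors.}
A diophantine condition on all harmonics would cost a fixed number of derivatives at every step. Instead, we leave the resonant terms in the remainder. We measure the remainder in an $\ell^\theta$ quasi-norm with a very small $\theta$, in the spirit of the fractional moment method \cite{AM}. By Markov's inequality the resonant terms usually carry a small fraction $\epsilon$ of the sum of $\theta$-th powers, and then their quasi-norm is smaller by the factor $\epsilon^{1/\theta}$. No derivative is lost.
\\[1mm]
{\it The twist.}
The measure estimates of section \ref{sec:KAM} need the frequency of the mode $j$ to depend mainly on its own action, uniformly in $j$. For this reason our norms also control first derivatives with sharp weights.

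\section{Preliminaries}

We fix the constants
\begin{equation}\label{const}
\ka:=10^{-3},\qquad \theta:=\ka/2,\qquad M:=2/\theta,\qquad p:=4M .
\end{equation}

\subsection{Actions and phases}

Writing $u=\sqrt{2/\pi}\sum u_j\sin jx$, equation \eqref{K} becomes
\begin{equation}\label{sys}
\ddot u_j+j^2m(\Sigma)u_j=0,\qquad \Sigma:=\sum_k k^2u_k^2 .
\end{equation}
We set $\hat z_j:=(ju_j-\ii\dot u_j)/\sqrt{2j}=\hat I_j^{1/2}e^{\ii\hat\ph_j/2}$, where $\hat\ph_j\in\T:=\R/4\pi\Z$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\beta_0$ such that the following holds for $\beta\ge\beta_0$ and $0<\delta<\delta_0(\beta,m)$. Put $\xi_j:=\delta j^{-\beta}$ and fix $\vartheta\in\T^\N$. Let $J_j\in(0,\xi_j]$ be independent random variables such that
\begin{equation}\label{dens}
\text{conditioned on any interval $\mathcal J\subset(0,\xi_j]$, $J_j$ has density at most } (1+j|\log\delta|)/|\mathcal J| .
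\end{equation}
Then there is an event $\mathcal G$, of probability at least $1-C\delta^\ka$, on which the solution of \eqref{sys} with $\hat I(0)=J$, $\hat\ph(0)=\vartheta$ is global and satisfies
\begin{equation}\label{stab}
|\hat I_j(t)-J_j|\le C\delta^{1/10}\xi_j,\qquad \forall t\in\R,\ j\ge1 .
\end{equation}
Moreover $\hat z(t)=\mathcal U(\om t)$, where $\om$ is rationally independent and $\mathcal U$ is an injective map on $\T^\N$ with continuous components. The set $\{(J,\vartheta):J\in\mathcal G\}$ is Borel.
\end{theorem}

Let us deduce Theorem \ref{thm:G}. For the data \eqref{data} the phases are independent of the actions, and $J_j=\frac\pi2\e^2j^{1-2s}\varrho_j$, where the $\varrho_j$ are independent with density $e^{-\varrho}$. Let $a:=\min\{1,s-s'-1/2\}$. With probability $1-O(\e)$ we have $\varrho_j\le j^a|\log\e|$ for all $j$. Conditioned on this event, the $J_j$ satisfy \eqref{dens} with $\delta=\frac\pi2\e^2|\log\e|$ and $\beta=2s-1-a$. Since $\sum j^{2s'-1-\beta}<\infty$, the bound \eqref{stab} gives the Sobolev estimate and the continuity of $\mathcal U$. We conclude by Fubini's theorem, after halving the angles.

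Until the end of section \ref{sec:KAM} we work on the invariant subspace of the modes $j\le N$. The constants $C$ may depend on $m$, but not on $N,\beta,\delta$, nor on the step of the iteration.

\subsection{Reversible vector fields}

A {\it chart} consists of a set $E=\{1,\dots,e\}$, possibly empty, and a centre $I^\circ\in\R^E$. The modes $i\in E$ are called {\it tangential}. Their variables are $y_i=I_i-I_i^\circ$ and an angle $\ph_i$. The other modes $j$ are called {\it normal}. They have three variables $I_j,X_j^+,X_j^-$, which stand for $|z_j|^2,z_j^2,\bar z_j^2$ and are treated as independent. There is also a clock $\ph_0\in\R$, on which no function depends.

Functions are series $F=\sum F_\mu\,\mu$ in the monomials
$$
\mu=e^{\ii l\cdot\ph}\,y^{\alpha}I^{\alpha'}(X^+)^{n^+}(X^-)^{n^-},\qquad
|\mu|:=|l|_1+|\alpha|_1+|\alpha'|_1+|n^+|_1+|n^-|_1 .
$$
The {\it charge} $\ell(\mu)\in\Z^N$ has components $l_i$ for $i\in E$ and $n_j^+-n_j^-$ for $j\notin E$.

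A {\it vector field} $W$ is a list of functions $g_0$; $f_i,g_i$ for $i\in E$; and $a_j,b_j^\pm$ for $j\notin E$. It acts as the derivation
\begin{equation}\label{act}
\begin{gathered}
W\ph_0=g_0,\qquad Wy_i=f_i,\qquad W\ph_i=g_i,\\
WX_j^\pm=\pm\ii a_jX_j^\pm+2b_j^\pm I_j,\qquad WI_j=b_j^+X_j^-+b_j^-X_j^+ .
\end{gathered}
\end{equation}
The second line is induced by the linear system for $(z_j,\bar z_j)$ with matrix
$A_j=\big(\begin{smallmatrix}\ii a_j/2&b_j^+\\ b_j^-&-\ii a_j/2\end{smallmatrix}\big)$.
The bracket $\ad_WV=[W,V]$ is the list with entries $Wf^V-Vf^W$, $Wg^V-Vg^W$ and $WA^V-VA^W+A^VA^W-A^WA^V$. It induces the commutator of the derivations.

All our vector fields are real: $f,g,a$ are real and $b^-=\overline{b^+}$ at real points. Setting $X_j^\pm=I_je^{\pm\ii\ph_j}$, each of them defines a vector field in the real coordinates $(I,\ph_0,\ph)\in\R^N\times\R\times\T^N$. For a normal mode, its action and angle components are
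\begin{equation}\label{polar}
f_j=b_j^+X_j^-+b_j^-X_j^+,\qquad g_j=a_j-\ii\,(b_j^+e^{-\ii\ph_j}-b_j^-e^{\ii\ph_j}).
\end{equation}
They are smooth also at $I_j=0$. Conjugacies will be understood in these coordinates.

A term $\mu$ in $f_i$, $g_i$, $g_0$ or $a_j$ has {\it harmonic} $\ell(\mu)$. A term $\mu$ in $b_j^\pm$ has harmonic $\ell(\mu)\mp e_j$, where $e_j$ is the $j$-th basis vector. Harmonics add under brackets. Let $\mN_\om$ be the constant field $g_0=\om_0$, $g_i=\om_i$, $a_j=\om_j$. Then $\ad_{\mN_\om}$ multiplies the terms of harmonic $\ell$ by $\ii\,\om\cdot\ell$, where $\om\cdot\ell=\sum_{j\ge1}\om_j\ell_j$.

Let $\iota$ be the involution $\ph\mapsto-\ph$, $X^+\leftrightarrow X^-$. A field is {\it reversible} if
$$
f\circ\iota=-f,\qquad g\circ\iota=g,\qquad a\circ\iota=a,\qquad b^\pm\circ\iota=-b^\mp,
$$
and {\it symmetric} if these identities hold with the opposite signs. Brackets with a symmetric field preserve both classes. Division by $\ii\,\om\cdot\ell$ turns reversible fields into symmetric ones. Monomials of charge zero are $\iota$-invariant. Hence {\it a reversible field of harmonic zero has vanishing action components}. Its angle components $\Om_j(I)$ depend only on $I$, and we call them its {\it frequencies}.

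\subsection{Functional setting}

{\bf Norms.} Given $h>0$ we define the radii $r_j:=hj^{-p}$. The weight of a monomial is $[\mu]_\s:=e^{\s|\mu|}\prod_j r_j^{d_j}$, where $d_j$ is its degree in $y_j$, or its total degree in $I_j,X_j^\pm$. For a {\it family} $\bF=(F_\alpha)$ of functions we set
$$
\hat F_\mu:=\sup_\alpha|F_{\alpha,\mu}|,\qquad \|\bF\|_\s^\theta:=\sum_\mu\big(\hat F_\mu[\mu]_\s\big)^\theta .
$$
Note that the supremum is inside the sum. The quantity $\|\cdot\|_\s^\theta$ is subadditive and submultiplicative, and it does not increase if coefficients are deleted. Also $|F_\alpha|\le\|\bF\|_\s$ on the complex domain $|{\rm Im}\,\ph_i|\le\s$, $|y_i|\le e^\s r_i$, $|I_j|,|X_j^\pm|\le e^\s r_j$.

Unless otherwise stated, $\nu:=h^{5/4}$. Let $\nabla\bF$ be the family of all the functions
$$
\nu k^{-1}\pa_{I_k}F_\alpha,\qquad \nu k^{-3}\pa_{X_k^\pm}F_\alpha,\qquad k\notin E .
$$
We put $\nn{\bF}_\s^\theta:=\|\bF\|_\s^\theta+\|\nabla\bF\|_{\s-1/2}^\theta$, which is again submultiplicative. For a vector field we define
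\begin{equation}\label{norm}
|W|_\s^\theta:=\nn{\big(g_0,\ i^Mf_i/r_i,\ g_i,\ ja_j,\ jb_j^\pm\big)}_\s^\theta+\big\|\big(j^Mb_j^\pm\big)\big\|_\s^\theta ,
\end{equation}
the families being indexed by all $i\in E$ and $j\notin E$.

\begin{lemma}\label{lem:br}{\bf (Brackets)}
Let $1\le\s-\vs<\s\le5$. Then
$$
\nn{W\bF}_{\s-\vs}\le C\vs^{-1}|W|_\s\nn{\bF}_\s,\qquad |[W,V]|_{\s-\vs}\le C\vs^{-1}|W|_\s|V|_\s .
$$
If $\vs^{-1}|W|_\s$ is small and $|c_k|\le1/k!$, then $|\sum_{k\ge1}c_k\,\ad_W^kV|_{\s-\vs}\le C\vs^{-1}|W|_\s|V|_\s$.
\end{lemma}

\begin{proof}
Let $\hat W$ be the series of the suprema of the coefficients of all the normalized components in \eqref{norm}. Apply $W$ to a monomial $\mu$. The contributions of the $g_i$ and $a_j$ add up to a series majorized by $|\mu|\hat W\mu$. The contribution of $f_j$ or $b_j^\pm$ is majorized by $C|\mu|j^{-M}\hat W$ times a bounded number of terms of weight at most $[\mu]$. Since $\sum j^{-M\theta}<\infty$, the majorant of $W\mu$ has norm at most $C|\mu|\,|W|_\s[\mu]_{\s-\vs}$. Multiplying by $\hat F_\mu$, summing $\theta$-th powers, and using $|\mu|e^{-\vs|\mu|}\le\vs^{-1}$, we get
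\begin{equation}\label{cauchy}
\|W\bF\|_{\s-\vs}\le C\vs^{-1}|W|_\s\|\bF\|_\s .
\end{equation}
In $\nabla(W\bF)$ the derivative may fall in three places.

If it falls on $\bF$, we apply \eqref{cauchy} to $\nabla\bF$, at width $\s-1/2$.

If it falls on the components of $W$, each $\mu$ produces at most $C|\mu|$ terms, each of norm at most $C|\mu|\,|W|_\s[\mu]_{\s-1/2}$. The powers of $|\mu|$ are absorbed by $e^{-|\mu|/2}$, so this part is bounded by $C|W|_\s\|\bF\|_\s$.

If it falls on the explicit factors $I_k,X_k^\pm$ in \eqref{act}, we obtain
$$
2(k^2b_k^\pm)\,\nu k^{-3}\pa_{X_k^\pm}F_\alpha,\qquad \pm\ii a_k\,\nu k^{-3}\pa_{X_k^\pm}F_\alpha,\qquad b_k^\mp\,\nu k^{-3}\pa_{I_k}F_\alpha .
$$
These are bounded by $C|W|_\s\|\nabla\bF\|_{\s-1/2}$, because $M\ge2$.

This proves the first estimate. The second follows from it and from \eqref{cauchy}, since the matrix commutator contains only products $ab$ and $bb$. Finally, $k$ brackets with loss $\vs/k$ each give $|\ad_W^kV|_{\s-\vs}\le k!\,(C\vs^{-1}|W|_\s)^k|V|_\s$, and we sum $\theta$-th powers.
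\end{proof}

As usual, the pull-back of $V$ by the time-one flow of $W$ is $e^{\ad_W}V$.

\medskip\noindent
{\bf Scales.} Let $K$ be a large absolute constant, fixed in section \ref{sec:aa}, and let $h_0:=K\delta$, $\beta\ge4p$. A chart {\it at scale} $h\le h_0$ has tangential set
\begin{equation}\label{E}
E(h):=\{j\le N:\ \xi_j>K^{-1}j^{-p}r_j\}.
\end{equation}
In particular $E(h_0)=\emptyset$. We write
$$
A\lesssim B\quad\Longleftrightarrow\quad A\le C\,|\log h|^C\,h^{-C/\beta}B ,
$$
where the exponents are absolute constants. Thus $i\lesssim1$ for all $i\in E(h^2)$. We use finitely many such inequalities. We choose $\beta_0$ so that all their exponents $C/\beta$ are less than $\ka^2$, and then we take $\delta$ small. The real region of the chart is
$$
\mK:=\{|y_i|\le r_i\ \ (i\in E),\quad |I_k|\le4\xi_k\ \ (k\le N)\}.
$$
On $\mK$, every normal mode satisfies $|I_k|\le k^{-p}r_k$.

\begin{lemma}\label{lem:fr}{\bf (Frequencies)}
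Let $Z$ be reversible and of harmonic zero, and let $\s\ge1$. Its frequencies are holomorphic and bounded by $C|Z|_\s$ for $|y_i|<2r_i$, $|I_k|<2r_k$. On $\mK$ they satisfy
$$
|\pa_{I_k}\Om^Z_j|\lesssim\nu^{-1}|Z|_\s\,\big(k/j+j^2\delta_{jk}\big),\qquad j,k\ge1 .
$$
\end{lemma}

\begin{proof}
We evaluate \eqref{polar} at $\ph=0$, $X^\pm=I$, which gives the first claim. The weights in \eqref{norm} provide the factor $1/j$ for normal $j$, while $1\lesssim1/j$ for tangential $j$. For tangential $k$ we use Cauchy's estimate and $r_k^{-1}\lesssim\nu^{-1}$. For normal $k$, the total derivative is $\pa_{I_k}+\pa_{X_k^+}+\pa_{X_k^-}$. The first term costs $k/\nu$ and the other two cost $k^3/\nu$, which suffices when $k=j$. When $k\ne j$, the components have charge zero in the mode $k$. Hence every monomial of their $X_k^\pm$-derivative contains $X_k^\mp$, and this gains $k^{-p}$ on $\mK$.
\end{proof}

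For a real tangent vector $\Delta=(\Delta I,\Delta\ph_0,\Delta\ph)$ we set
$$
|\Delta|_h:=\max\big\{\sup_k|\Delta I_k|/r_k,\ \ |\Delta\ph_0|,\ \ \sup_k|\Delta\ph_k|/k\big\}.
$$

\begin{lemma}\label{lem:fl}{\bf (Flows)}
Let $|W|_\s\le h^{1/6}$ with $\s\ge1$. Let $\Phi$ be its flow at time $1$ or $-1$, starting from $|y_i|\le r_i/2$, $|I_k|\le3\xi_k$. Then $\Phi$ moves each angle and the clock by at most $h^{1/10}$, and $I_k$ by at most $h^{1/10}\min\{\xi_k,r_k\}$. For $\Delta':=D\Phi\,\Delta$,
\begin{gather}
|\Delta'I_k-\Delta I_k|\le h^{1/10}k^{-2}r_k|\Delta|_h,\qquad |\Delta'\ph_k-\Delta\ph_k|\le h^{1/10}|\Delta|_h,\label{fl1}\\
|\Delta'I_k|\le(1+h^{1/10})|\Delta I_k|+h^{1/10}\xi_k|\Delta|_h\qquad\text{for }k\notin E.\label{fl2}
\end{gather}
\end{lemma}

\begin{proof}
On $\mK$ the angle components are $O(|W|_\s)$. The action components are $O(|W|_\s i^{-M}r_i)$ for $i\in E$, where $r_i\lesssim\xi_i$, and $O(|W|_\s k^{-M}|I_k|)$ for $k\notin E$. So the trajectory stays in $\mK$ and the first claim holds. On $\mK$ we have $|\Delta X_k^\pm|\le2r_k|\Delta|_h$ for $k\notin E$, and $|\Delta\ph_i|\lesssim|\Delta|_h$ for $i\in E$. Cauchy's estimate gives $|DF\,\Delta|\lesssim\|F\|_\s|\Delta|_h$ for each component $F$. The explicit factors $e^{\pm\ii\ph_k}$ in \eqref{polar} cost a factor $k$, which is absorbed by $|b_k^\pm|\le k^{-M}|W|_\s$. Gronwall's lemma yields \eqref{fl1} and \eqref{fl2}.
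\end{proof}

\section{Reduction of the highest orders}\label{sec:red}

In this section all the modes are normal. Let $\varkappa:=m'(0)/4\neq0$ and $\om^0:=(1,2,4,\dots,2N)$, the first entry being the frequency of the clock.

\begin{proposition}\label{prop:red}
Let $h=h_0$. After a reparametrization of time, system \eqref{sys} with the clock $\ph_0=t$ is conjugated by a map $\Phi_{-1}\circ\Phi_0$ to a reversible field $V_0=\mN_{\om^0}+T+P$ with the following properties.

$(i)$ $T$ has harmonic zero, $P$ has no term of harmonic zero, $|T|_2\le Ch_0$ and $|P|_2\le Ch_0^2$.

$(ii)$ The frequencies $\Om$ of $\mN_{\om^0}+T$ satisfy on $\mK$, with $\epsilon=h_0^{1/20}$ and for $j,k\ge1$,
\begin{equation}\label{twist}
|\Om_j-2j|\le\epsilon,\qquad |\pa_{I_k}\Om_j-2\varkappa j^2\delta_{jk}|\le\epsilon\,\big(k/j+j^2\delta_{jk}\big).
\end{equation}

$(iii)$ $\Phi_0$ is the time-one flow of a field $W_0$ with $|W_0|_2\le Ch_0$. The map $\Phi_{-1}$ and its inverse have the form $z_j\mapsto G_jz_j$, with $G_j$ real-linear. The entries of $G_j-1$ are holomorphic in $(I,X^\pm)$ and $O(h_0)$ on the polydisc of radii $2r_k$, uniformly in $j$.
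\end{proposition}

By $(iii)$ and Cauchy's estimate, on $\mK$ the maps $\Phi_{-1}^{\pm1}$ move the angles by $O(h_0)$ and multiply each action by $1+O(h_0)$. Their differentials satisfy
\begin{equation}\label{fl0}
\Delta'I_k=(1+O(h_0))\Delta I_k+O(h_0k\xi_k)|\Delta|_{h_0},\qquad \Delta'\ph_k=\Delta\ph_k+O(h_0k)|\Delta|_{h_0}.
\end{equation}
We prove the proposition in three steps.

\subsection{Reparametrization of time}

Let $c:=m(\Sigma)^{1/2}$, $d\tau:=c\,dt$ and $\psi_j:=c^{1/2}u_j$. From now on a prime denotes $d/d\tau$. Then \eqref{sys} becomes
$$
\psi_j''+(j^2-q)\psi_j=0,\qquad q:=(c^{1/2})''/c^{1/2},
$$
whose leading coefficient is constant. Since $S:=\sum j^2\psi_j^2=c\Sigma$, we have $c^{1/2}=\chi(S)$, where $\chi$ is analytic, $\chi(0)=1$ and $\chi_S(0)=\varkappa$. Put $z_j:=(j\psi_j-\ii\psi_j')/\sqrt{2j}$ and introduce the {\it moments}
$$
H_a:=\sum_k k^aI_k,\qquad Y_a^\pm:=\sum_k k^a(X_k^+\pm X_k^-).
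$$
Then $S=H_1+\frac12Y_1^+$, $S'=\ii Y_2^-$ and $S''=-2Y_3^++2qS$. Solving for $q$, we find
\begin{equation}\label{q}
q=-\frac{2\chi_SY_3^++\chi_{SS}(Y_2^-)^2}{\chi-2S\chi_S}=-2\varkappa Y_3^++\text{higher order terms}.
\end{equation}
The equations read $z_j'=\ii jz_j-\frac{\ii q}{2j}(z_j+\bar z_j)$ and $\ph_0'=\chi(S)^{-2}$. Apart from the clock, this is the reversible field $\mN_{\om^0}+q\mZ$, where $\mZ$ has components $a_k=-1/k$ and $b_k^\pm=\mp\ii/(2k)$.

The change of variables is $\psi_j=\chi u_j$, $\psi_j'=\chi^{-1}\dot u_j+\chi'u_j$. Here $\chi,\chi'$ are analytic functions of $(S,S')$, and also of $(\Sigma,d\Sigma/dt)$. So the change and its inverse have the form stated in $(iii)$.

\subsection{Descent method}

Here we use the norms with $h=\nu=\bar h$, a small constant independent of $N$ and $\delta$. For $a\le a'$, we say that a family $(F_j)$ has {\it type} $(a,a')$ if
$$
\|(j^{-a}F_j)\|_5+\|\nabla(j^{-a'}F_j)\|_{9/2}\le C\bar h .
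$$
The product of types $(a,a')$ and $(b,b')$ has type $(a+b,\max\{a+b',a'+b\})$.

Let $q_j$ be the function $q$ with the modes $k\ge j$ set to zero. In this subsection a dot denotes the derivative along $\mN_{\om^0}+q_j\mZ$, and $q_j^{(r)}$ is the $r$-th such derivative of $q_j$. The field $\mN_{\om^0}$ maps $Y_a^\pm$ to $2\ii Y_{a+1}^\mp$. The field $\mZ$ maps $Y_a^\pm$ and $H_a$ to combinations of $Y_{a-1}^\pm$ and $H_{a-1}$. Therefore $q_j^{(r)}$ is a fixed analytic function, vanishing at $0$, of the moments $Y_a^\pm$ with $a\le3+r$ and $H_a$ with $a\le1+r$, all truncated to $k<j$. Since $k<j$ in these sums, and by the choice of $p$,
\begin{equation}\label{types}
q_j^{(r)}\text{ has type }(0,r),\qquad \mZ q_j^{(r)}\text{ has type }(0,r+1),\qquad r\le2M .
\end{equation}
The difference $q-q_j$ is a sum of tails $\sum_{k\ge j}$ of the moments in \eqref{q}, multiplied by analytic functions of full and truncated moments. Since $j^M\le k^M$ in the tails, $q-q_j$ has type $(-M,0)$.

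Give $q_j^{(r)}$ the weight $r+2$. We look for $\rho_j=1+\sum_{r=1}^Mj^{-2r}Q_r$, where $Q_r$ is a homogeneous polynomial of weight $2r$ in $q_j,\dot q_j,\dots$. Set
$$
\upsilon_j:=\frac{\dot\rho_j}{2\rho_j},\qquad \mathcal E_j:=j^2(1-\rho_j^2)-q_j-\dot\upsilon_j+\upsilon_j^2 .
$$
The coefficient of $j^{2-2r}$ in the expansion of $\mathcal E_j$ is $-2Q_r$ plus a polynomial of weight $2r$ determined by $Q_1,\dots,Q_{r-1}$. We choose $Q_r$ recursively so that it vanishes for $r\le M$. Then $\rho_j^2\mathcal E_j$ is a finite sum of terms $j^{2-2r}\times(\text{weight }2r)$ with $r>M$. By \eqref{types}, the types are
$$
\rho_j-1:\ (-2,-2),\qquad \upsilon_j:\ (-2,-1),\qquad \mZ\rho_j,\ \mZ\upsilon_j:\ (-2,0),\qquad \mathcal E_j:\ (-2M,0).
$$
Define the new variables
$$
\tilde z_j:=\big(j\rho_j^{1/2}\psi_j-\ii\rho_j^{-1/2}(\psi_j'+\upsilon_j\psi_j)\big)/\sqrt{2j}.
$$
We have $\rho_j'=\dot\rho_j+(q-q_j)\mZ\rho_j$, and similarly for $\upsilon_j$. A direct computation then gives $\tilde z_j'=\frac\ii2a_j\tilde z_j+b_j^+\bar{\tilde z}_j$, with
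\begin{equation}\label{ab}
\begin{gathered}
a_j=2j\rho_j-\frac{D_j}{j},\qquad b_j^\pm=\mp\frac{\ii D_j}{2j}+\frac{(q-q_j)\mZ\rho_j}{2\rho_j},\\
D_j:=\rho_j^{-1}\big((q-q_j)(1+\mZ\upsilon_j)-\mathcal E_j\big).
\end{gathered}
\end{equation}
Thus $a_j-2j$ has type $(-1,-1)$ and $b_j^\pm$ has type $(-M,-1)$, as required in \eqref{norm}. The clock component minus $1$ has type $(0,0)$. The field is reversible because $\rho_j$ is even under $\iota$ and $\upsilon_j$ is odd.

It remains to express these coefficients in the new variables. Write $w_k=(I_k,X_k^+,X_k^-)$. Then $w_k=(1+\Gamma_k(w))\tilde w_k$, where the matrices $\Gamma_k$ have type $(-2,-2)$ and depend only on the modes less than $k$. Consider any substitution $w_k=(1+B_k(\tilde w))\tilde w_k$ with $\nn{(k^2B_k)}_4$ small. We claim that
\begin{equation}\label{subst}
\|\bF\circ w\|_4\le\|\bF\|_5,\qquad \nn{\bF\circ w}_4\le C\nn{\bF}_5 .
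\end{equation}
Each variable is replaced by a series whose norm is at most twice its weight, and this gives the first bound. For the second we apply the chain rule, which produces the three kinds of terms met in Lemma \ref{lem:br}. The terms $(\nabla\bF)\circ w$ are estimated by substitution. The terms $B_k\,(\pa_{w_k}\bF)\circ w$ are bounded because $k^2B_k$ is bounded. The terms containing $\nabla B$ are bounded by $C\|\bF\|_5$, using the spare width $1/2$.

By \eqref{subst}, the iteration $B\mapsto\Gamma((1+B)\tilde w)$ started from $B=0$ stays in the ball $\nn{(k^2B_k)}_4\le C\bar h$. It is triangular, so after $N$ steps it becomes stationary and gives the inverse change of variables. By \eqref{subst} again, the transformed field $V_{-1}$ satisfies $|V_{-1}-\mN_{\om^0}|_4\le C\bar h$. We denote by $\Phi_{-1}$ the map $\tilde z\mapsto\hat z$, and we drop the tildes.

\subsection{Birkhoff normal form}

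Write $V_{-1}=\mN_{\om^0}+V^{(1)}+V^{(2)}$, where the components of $V^{(1)}$ are linear in $w$ and those of $V^{(2)}$ are of higher degree. At scale $h_0$, homogeneity gives $|V^{(1)}|_4\le Ch_0$ and $|V^{(2)}|_4\le Ch_0^2$.

The linear parts of $q$ and $q_j^{(r)}$ contain no $I_k$, and $\rho_j,\mathcal E_j$ do not depend on the mode $j$. By \eqref{q} and \eqref{ab}, the part $T^{(1)}$ of $V^{(1)}$ of harmonic zero has $a_j=0$ and $b_j^\pm=\pm\ii\varkappa j^2X_j^\pm$. By \eqref{polar} its frequencies are $2\varkappa j^2I_j$.

The other harmonics of $V^{(1)}$ satisfy $1\le|\ell|_1\le2$, hence $|\om^0\cdot\ell|\ge2$. So there is a symmetric field $W_0$ with $[\mN_{\om^0},W_0]=V^{(1)}-T^{(1)}$ and $|W_0|_4\le Ch_0$. By Lemma \ref{lem:br},
$$
V_0:=e^{\ad_{W_0}}V_{-1}=\mN_{\om^0}+T^{(1)}+R,\qquad |R|_2\le Ch_0^2 .
$$
We add to $T^{(1)}$ the part of $R$ of harmonic zero. Lemma \ref{lem:fr} gives \eqref{twist}, and Proposition \ref{prop:red} is proved. \qed

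\section{Action-angle variables}\label{sec:aa}

\begin{definition}\label{def:nf}
A {\sc normal form at scale $h$} is a reversible field $V=\mN_\om+T+P$ in a chart at scale $h$, with the following properties. The field $T$ has harmonic zero, and $P$ has no term of harmonic zero. For some $\s\in[5/4,2]$,
$$
|T|_\s\le h^{1-\ka/2},\qquad |P|_\s\le h^{6/5}.
$$
The frequencies $\Om$ of $\mN_\om+T$ satisfy \eqref{twist} on $\mK$, for some $\epsilon\le2h_0^{1/20}$.
\end{definition}

Given such a normal form, we set
$$
\lambda:=h^{1+10\ka},\quad \gamma:=h^{1+12\ka},\quad h_+:=h^{1+13\ka},\quad \vs:=|\log h|^{-1},\quad L:=\vs^{-2}.
$$
A mode $j$ is called {\it large} if $\xi_j\ge\lambda$, and {\it small} otherwise. By \eqref{E}, the modes of $E=E(h)$ are large, and the large modes belong to $E_+:=E(h_+)$. Let $I^*\in\R^N$ satisfy
\begin{equation}\label{centre}
|I_i^*-I_i^\circ|\le h^{\ka/2}r_i\quad(i\in E),\qquad |I_k^*|\le2\xi_k\quad(k\le N).
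\end{equation}
We pass to the chart at scale $h_+$ centred at $(I_i^*)_{i\in E_+}$. This means that we translate the $y_i$ for $i\in E$, and substitute
$$
I_i=I_i^*+y_i,\qquad X_i^\pm=(I_i^*+y_i)e^{\pm\ii\ph_i}\qquad\text{for } i\in E_+\setminus E .
$$
The components of these new tangential modes are given by \eqref{polar}. Harmonics are unchanged, and the new real region $\mK_+$ is contained in $\mK$. The new norms carry a superscript $+$.

\begin{lemma}\label{lem:aa}
We have $|P|_\s^+\lesssim h^{6/5-13\ka}$. Moreover $\mN_\om+T=\mN_{\om^+}+T^+$, where $\om^+:=\Om(I^*)$ and $|T^+|^+_\s\lesssim h_+h^{-\ka/2}$.
\end{lemma}

\begin{proof}
First use, in the new chart, the intermediate radii $r_j/K$. Since $\xi_i\le r_i/K$ for $i\notin E$, each old variable $y_j,I_j,X_j^\pm$ becomes a series of norm at most $C(h^{\ka/2}+K^{-1})r_j$. This is at most $r_j$ if $K$ is large, and we fix $K$ accordingly. Hence the substitution does not increase the norm of a monomial, or of a family. The same is then true for the smaller radii $h_+j^{-p}$.

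The derivatives in $\nabla$ commute with the substitution. Their weight is multiplied by $\nu_+/\nu=(h_+/h)^{5/4}$. The conversion \eqref{polar} involves $\lesssim1$ modes, with indices $\lesssim1$. The only other change in \eqref{norm} is that the action components are now divided by radii smaller by the factor $h_+/h$. This proves the bound for $P$.

The field $T$ has no action components, and its components do not depend on the tangential angles. So each of their non-constant monomials gains $Kh_+/h$ when we pass from the intermediate radii to the final ones. The constant terms of $T^+$ are obtained by evaluating these non-constant parts at the point $I^*$, which lies in the new domain. They therefore obey the same bound. The family $\nabla T$ gains $\nu_+/\nu$.
\end{proof}

We split $P=P^{\rm res}+P^{\rm nr}$, where $P^{\rm res}$ collects the harmonics with $|\om^+\cdot\ell|<\gamma$. In the {\it old} chart, definition \eqref{norm} has the form
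$$
|P|_\s^\theta=\sum_\mu\mathfrak m(\mu),
$$
where $\mathfrak m(\mu)\ge0$ is the sum of the contributions of $\mu$ to the three series involved. The numbers $\mathfrak m(\mu)$ do not depend on $I^*$.

\begin{definition}\label{def:adm}
A harmonic $\ell$ is {\sc transversal} if $\ell_k\ne0$ for some large $k$, $\sum_{j\text{ small}}|\ell_j|\le2$, and $|\ell|_1\le L+2$. A monomial $\mu$ with $|\mu|\le L$ is {\sc exposed} at $I^*$ if $|\Om(I^*)\cdot\ell|<\gamma$ for some transversal harmonic
\begin{equation}\label{cand}
\ell\in\ell(\mu)+\{0,\pm e_j:j\le N\}+\{0,\pm e_i:i\in E_+\}.
\end{equation}
The point $I^*$ is {\sc admissible} if $\sum_{\mu\text{ exposed}}\mathfrak m(\mu)\le h^{\ka/2}\sum_\mu\mathfrak m(\mu)$.
\end{definition}

\begin{lemma}\label{lem:res}{\bf (Resonant terms)}
If $I^*$ is admissible, then $|P^{\rm res}|^+_{\s-\vs}\lesssim h^{6/5+16\ka}$.
\end{lemma}

\begin{proof}
The monomials with $|\mu|>L$ gain $e^{-\vs L}=h$ from the loss of width. The exposed ones have total norm at most $h^{\ka/(2\theta)}|P|_\s=h|P|_\s$. As in Lemma \ref{lem:aa}, both kinds contribute $\lesssim h^{1-13\ka}h^{6/5}$.

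The $\nabla$-part of the new components $g_0,g_i,a_j,b_j^\pm$ gains $\nu_+/\nu\le h^{16\ka}$, which is what we need.

It remains to estimate these components themselves, the new action components $f_i$, and $\nabla f_i$. We only have to consider monomials $\mu$ which are not exposed and satisfy $|\mu|\le L$. In each of these cases the harmonic $\ell$ of the term has the form \eqref{cand}. Since the term belongs to $P^{\rm res}$, $\ell$ is not transversal. By \eqref{twist}, $|\om^+\cdot\ell|\ge1$ whenever $1\le|\ell|_1\le2$. Hence
$$
\sum_{j\text{ small}}|\ell_j|\ge3 .
$$
Small modes are normal in the old chart. Under the substitution, each variable of a small mode gains a factor $\lesssim\lambda/h=h^{10\ka}$. We count these variables.
\begin{itemize}
\item In $g_0,g_i,a_j,b_j^\pm$ the harmonic differs from $\ell(\mu)$ by at most one unit. So there are at least two such variables, and the gain is $h^{20\ka}$.
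\item In $f_i$ the harmonic equals the charge of the monomial, where for $i\in E_+\setminus E$ we include the factor $X_i^\mp$ of \eqref{polar}. So there are at least three such variables. After the loss $h/h_+$, the gain is $h^{17\ka}$.
\item In $\nabla f_i$ one variable has been differentiated, and at least two remain. The gain is $h^{20\ka}(h/h_+)(\nu_+/\nu)\le h^{23\ka}$. \qedhere
\end{itemize}
\end{proof}

\section{The normal form step}

\begin{proposition}\label{prop:step}
Let $V$ be a normal form at scale $h$, and let $I^*$ satisfy \eqref{centre} and be admissible. Put $\s_+:=\s-102\vs$. In the new chart there is a symmetric field $W$, with $|W|^+_{\s_+}\le h_+^{1/6}$, such that
$$
e^{\ad_W}V=\mN_{\om^+}+T_+ +P_+,\qquad |T_+|^+_{\s_+}\le h_+^{1-\ka/2},\qquad |P_+|^+_{\s_+}\le h_+^{6/5}.
$$
This field is reversible, $T_+$ has harmonic zero, and $P_+$ has no term of harmonic zero. The new frequencies satisfy \eqref{twist} on $\mK_+$ with $\epsilon+h_+^{1/20}$ in place of $\epsilon$.
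\end{proposition}

\begin{proof}
All the norms are those of the new chart, and each use of Lemma \ref{lem:br} costs the width $\vs$. On the harmonics with $|\om^+\cdot\ell|\ge\gamma$, the operator $\mL:=\ad_{\mN_{\om^+}}$ has an inverse of norm at most $\gamma^{-1}$. Brackets with $T^+$ preserve harmonics. So we may define
$$
W^{(0)}:=\mL^{-1}P^{\rm nr},\qquad W^{(k+1)}:=-\mL^{-1}[T^+,W^{(k)}],\qquad W:=\sum_{k=0}^{99}W^{(k)} .
$$
Then $[\mN_{\om^+}+T^+,W]=P^{\rm nr}+R_1$, where $R_1:=[T^+,W^{(99)}]$. By Lemma \ref{lem:aa} we have $|T^+|/\gamma\lesssim h^{\ka/2}$, and therefore
$$
|W|\lesssim h^{1/5-25\ka},\qquad |R_1|\lesssim h^{50\ka}h^{6/5-13\ka}.
$$
The Lie series gives $e^{\ad_W}V=\mN_{\om^+}+T^++P^{\rm res}-R_1+R_2$, where
$$
R_2:=\sum_{k\ge1}\frac{\ad_W^kP}{k!}-\sum_{k\ge1}\frac{\ad_W^k(P^{\rm nr}+R_1)}{(k+1)!},\qquad |R_2|\lesssim h^{7/5-38\ka}.
$$
Neither $P^{\rm res}$ nor $R_1$ has terms of harmonic zero. Let $Z$ be the part of $R_2$ of harmonic zero, and put
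$$
T_+:=T^++Z,\qquad P_+:=P^{\rm res}-R_1+R_2-Z .
$$
Lemmata \ref{lem:aa} and \ref{lem:res} give $|T_+|\lesssim h_+h^{-\ka/2}$ and $|P_+|\lesssim h^{6/5+16\ka}$. These imply the stated bounds, because
$$
h_+^{1-\ka/2}=h_+h^{-\ka/2-13\ka^2/2},\qquad h_+^{6/5}=h^{6/5+78\ka/5}.
$$
Finally $|Z|/\nu_+\lesssim h^{0.09}$, so Lemma \ref{lem:fr} gives the claim on the frequencies.
\end{proof}

\section{The KAM iteration}\label{sec:KAM}

Let $h_{n+1}:=h_n^{1+13\ka}$, and let $\gamma_n,\vs_n$ be the corresponding constants of section \ref{sec:aa}. For $\delta$ small, the widths $\s_n:=2-102\sum_{k<n}\vs_k$ stay above $5/4$. Also $\sum_{k\ge n}h_k^a\le2h_n^a$ for each of the fixed exponents $a>0$ used below.

Put $d_n:=h_n^{1+\ka}$. We define nested partitions $\mathcal Q_n$ of $\prod_{j\le N}(0,\xi_j]$ into boxes. At step $n$, every side longer than $d_n$ is cut into equal intervals of length between $d_n/2$ and $d_n$. With $\|\Delta J\|:=\sup_kk^p|\Delta J_k|$, a box of $\mathcal Q_n$ has diameter at most $\sup_kk^p\min\{d_n,\xi_k\}\lesssim d_n$. We also fix an enumeration $\ell^1,\ell^2,\dots$ of the nonzero finitely supported integer vectors.

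\begin{theorem}\label{thm:it}{\bf (Iteration)}
There are families $\mB_n\subset\mathcal Q_n$, with $\mB_0=\mathcal Q_0$ and each box of $\mB_{n+1}$ contained in a box of $\mB_n$, such that the following holds for every $B\in\mB_n$.
\begin{itemize}
\item[$({\cal P}1)_n$] There is a normal form $V_n=e^{\ad_{W_n}}V_{n-1}=\mN_{\om^n}+T_n+P_n$ at scale $h_n$, with width $\s_n$ and $\epsilon=\sum_{k\le n}h_k^{1/20}$. Here $V_{n-1}$ is the field of the parent box, and $|W_n|_{\s_n}\le h_n^{1/6}$. We denote by $\Phi_n$ the time-one flow of $W_n$.
\item[$({\cal P}2)_n$] For $J\in B$, the coordinates $(I^n,\ph^n)$ of $\Phi_n^{-1}\circ\dots\circ\Phi_{-1}^{-1}(J,\vartheta)$ satisfy \eqref{centre} at scale $h_n$. For $\|\Delta J\|\le1$, their variations satisfy
\begin{align}
\Delta I^n_k&=(1+O(h_0))\Delta J_k+O(h_0^{1/10})\,k^{-p-2},\label{J1}\\
|\Delta I_k^n|&\le C\xi_k/h_n\qquad\text{if }k\notin E(h_n)\text{ and }\Delta J_k=0 .\label{J2}
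\end{align}
\item[$({\cal P}3)_n$] $|\om^n\cdot\ell^k|\ge\gamma_{n-1}$ for each $k<n$ such that $\ell^k\in\Z^N$ is transversal at scale $h_{n-1}$.
\item[$({\cal P}4)_n$] {\rm (Measure).} Conditioned on $B$, the boxes of $\mathcal Q_{n+1}\setminus\mB_{n+1}$ have probability at most $h_n^\ka$.
\end{itemize}
\end{theorem}

\begin{proof}
{\sc Step 1:} {\it Construction, and proof of $({\cal P}1)$, $({\cal P}3)$.}
For $n=0$ we use Proposition \ref{prop:red}. Assume $({\cal P}1)_n$ and $({\cal P}2)_n$. Let $B_+\in\mathcal Q_{n+1}$ be a box contained in $B$, let $J^*$ be its midpoint, and put $I^*:=I^n(J^*)$. We keep $B_+$ in $\mB_{n+1}$ if $I^*$ is admissible and $\om^{n+1}:=\Om(I^*)$ satisfies $({\cal P}3)_{n+1}$. Then Proposition \ref{prop:step} gives $({\cal P}1)_{n+1}$.

\smallskip
{\sc Step 2:} {\it Proof of $({\cal P}2)$.}
For $n=0$ the position estimate follows from Proposition \ref{prop:red} and Lemma \ref{lem:fl}. For $J\in B_+$, \eqref{J1} gives $|I_i^n(J)-I_i^*|\lesssim d_{n+1}$. Hence Lemma \ref{lem:fl} applies in the new chart, and it yields the first inequality of \eqref{centre} at scale $h_{n+1}$. Summing the displacements, we get $|I_k^{n+1}-J_k|\le Ch_0^{1/10}\xi_k$, which gives the second.

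Let $\Delta^n$ be the variation of the coordinates at step $n$. The quantity $h|\Delta|_h$ does not increase when $h$ decreases. So \eqref{fl0} and \eqref{fl1} give by induction $h_n|\Delta^n|_{h_n}\le2$. By \eqref{fl1}, the $n$-th step then changes $\Delta I_k$ by at most $2h_n^{1/10}k^{-p-2}$, and this proves \eqref{J1}. A mode $k\notin E(h_n)$ has been normal at all the earlier steps. So \eqref{J2} follows from \eqref{fl0} and \eqref{fl2}.

\smallskip
{\sc Step 3:} {\it Proof of $({\cal P}4)$.}
We write $h=h_n$, and $G_\ell(J):=\Om(I^n(J))\cdot\ell$ for $J\in B$.

\begin{lemma}\label{lem:tr}
If $\ell$ is transversal, then $\mathbb P\big(|G_\ell|<2\gamma\ \big|\ B\big)\lesssim h^{2\ka}$.
\end{lemma}

\begin{proof}
Let $k_0$ be a large mode which maximizes $k|\ell_k|$ among the large modes, and let $A\ge1$ be the maximum. Then $\sum_j|\ell_j|/j\le A\sum j^{-2}+2\le4A$. By \eqref{twist}, on $\mK$,
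$$
|\pa_{I_{k_0}}\Om\cdot\ell|\ge2|\varkappa|k_0A-5\epsilon k_0A\ge|\varkappa| .
$$
Fix $\bar J\in B$. Let $k$ be a large mode which maximizes $k^{-p}|\pa_{I_k}\Om\cdot\ell|$ at $I^n(\bar J)$ among the large modes, and let $D$ be the maximum. Since $k_0\lesssim1$, we have $1\lesssim D$.

By Lemma \ref{lem:fr}, $\Om-\om^n$ is holomorphic and $O(h^{1-\ka/2})$ on a polydisc of radii $2r_j$. By \eqref{J1}, as $J$ runs over $B$ each $I^n_j$ varies by $\lesssim h^\ka r_j$. So, by Cauchy's estimate, $\pa_{I_i}\Om\cdot\ell$ varies over $B$ by $\lesssim h^{\ka/2}$ for every large $i$.

We now differentiate $G_\ell$ in the direction $\Delta J=k^{-p}e_k$. By \eqref{J1}, the large modes contribute a term of modulus at least
$$
D\Big(1-Ch_0^{1/10}\sum_i i^{-2}\Big)-Ch^{\ka/3}\ge3D/4 .
$$
By \eqref{twist} and \eqref{J2}, the small modes contribute at most
$$
C|\ell|_1\sum_{j\text{ small}}j^2\xi_j/h\lesssim\lambda/h=h^{10\ka}.
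$$
Hence $|\pa_{J_k}G_\ell|\ge D/2$ on the whole of $B$. On each line parallel to $e_k$, the set $\{|G_\ell|<2\gamma\}$ is therefore an interval of length $\lesssim\gamma$. The $k$-th side of $B$ has length at least $\min\{\xi_k,d_n/2\}\ge\lambda$. By \eqref{dens} and Fubini's theorem, the probability is $\lesssim\gamma/\lambda=h^{2\ka}$.
\end{proof}

By \eqref{twist} and \eqref{J1}, if $|\ell|_1\le L+2$ then $G_\ell$ varies by $\lesssim d_n$ on $B$, and by $\lesssim d_{n+1}$ on each $B_+$. In particular, $|\Om(I^*)\cdot\ell|<\gamma$ implies $|G_\ell|<2\gamma$ on $B_+$.

Fix a monomial $\mu$ with $|\mu|\le L$. In \eqref{cand} there are $\lesssim1$ choices of the last summand. Fix one, and fix the sign of $e_j$. Since $|\Om_j-2j|\le\epsilon$, there are at most two values of $j$ for which $|G_\ell|<2\gamma$ somewhere on $B$. By Lemma \ref{lem:tr}, the boxes $B_+$ at which $\mu$ is exposed have conditional probability $\lesssim h^{2\ka}$. The numbers $\mathfrak m(\mu)$ depend only on $B$, so that
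$$
\mathbb E\Big[\sum_{\mu\text{ exposed}}\mathfrak m(\mu)\ \Big|\ B\Big]\lesssim h^{2\ka}\sum_\mu\mathfrak m(\mu).
$$
By Markov's inequality, $I^*$ fails to be admissible with probability $\lesssim h^{3\ka/2}$. The conditions $({\cal P}3)_{n+1}$ involve at most $n\lesssim1$ harmonics, and they fail with probability $\lesssim h^{2\ka}$. This proves $({\cal P}4)_n$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{thm:main}.}
Let $\mathcal G_N$ be the set of the $J$ whose first $N$ components belong to a box of $\mB_n$ for every $n$. By $({\cal P}4)$, $\mathbb P(\mathcal G_N)\ge1-2h_0^\ka$. Hence $\mathcal G:=\limsup_N\mathcal G_N$ satisfies the same bound. Each selection in Step 1 is decided by inequalities between Borel functions of $\vartheta$, which gives the claimed measurability.

\smallskip\noindent
{\it Invariant tori for fixed $N$.}
For $J\in\mathcal G_N$ and $\ph\in\T^N$ define
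$$
\Theta_n(\ph):=\Phi_{-1}\circ\dots\circ\Phi_n\big(I^n(J),0,\ph\big)=\big(\hat I(\ph),\ \varpi(\ph),\ \ph+U(\ph)\big).
$$
The displacement bounds of Lemma \ref{lem:fl} show that each intermediate point lies in the region where the next map is controlled. They also give
\begin{equation}\label{unif}
|\hat I_k(\ph)-J_k|\le Ch_0^{1/10}\xi_k,\qquad |\varpi|\le1,\qquad |U_k|\le1 .
\end{equation}
We have $|\Delta|_{h_{n-1}}\le|\Delta|_{h_n}$. By \eqref{fl1} and \eqref{fl0}, the differential of $\Phi_{-1}\circ\dots\circ\Phi_n$ therefore has norm at most $2$ from $|\cdot|_{h_n}$ to $|\cdot|_{h_0}$. It changes each $\Delta\ph_k/k$ by at most $Ch_0^{1/10}|\Delta|_{h_n}$. Consequently, for the distance
$$
d(\ph,\ph'):=\sup_k k^{-1}{\rm dist}(\ph_k,\ph'_k),
$$
the maps $\Theta_n$ are $2$-Lipschitz, and the functions $U_k/k$ are $\frac12$-Lipschitz.

The points $\Phi_{n+1}(I^{n+1}(J),0,\ph)$ and $(I^n(J),0,\ph)$ are at distance $O(h_n^{1/10})$ in $|\cdot|_{h_n}$. So $\Theta_n$ converges uniformly to a map $\Theta$ with the same bounds. The angles $\ph^n(J)$ also converge, so the initial datum lies on the image of $\Theta$, up to the value of the clock. By Lemma \ref{lem:fr}, $|\om^{n+1}-\om^n|_\infty\le Ch_n^{1-\ka/2}$, and hence $\om^n$ converges to some $\om$.

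On the torus $\{I=I^n(J)\}$ we have $|V_n-\mN_{\om^n}|_{h_n}\le Ch_n^{1-\ka/2}$. Passing to the limit in the integral form of the equations, we find that
\begin{equation}\label{conj}
\tau\mapsto\Theta(\ph+\om\tau)+(0,\om_0\tau,0)
\end{equation}
solves the reparametrized system for every $\ph$.

Fix a finitely supported $\ell\ne0$. There is an $n$, as large as we wish and independent of $N\ge\max{\rm supp}\,\ell$, for which $({\cal P}3)_{n+1}$ applies to $\ell$. Since $h_{n+1}^{1-\ka/2}=o(\gamma_n)$, we obtain
\begin{equation}\label{nonres}
|\om\cdot\ell|\ge\gamma_n/2>0 .
\end{equation}
Thus the orbit of the datum is dense in the torus, and in particular $\hat I_k\ge0$ on it.

\smallskip\noindent
{\it The limit $N\to\infty$.}
Let $J\in\mathcal G$, and let $N\to\infty$ along integers for which $J\in\mathcal G_N$. The distance $d$ induces the product topology on the compact space $\T^\N$. By the Ascoli-Arzel\`a theorem and a diagonal argument, along a subsequence all the components of $\Theta$ converge uniformly, and the frequencies and the initial angles converge. The Lipschitz bounds, \eqref{unif} and \eqref{nonres} persist. By \eqref{unif} the series $\Sigma$ converges uniformly. So \eqref{conj} solves the full system
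$$
\frac{du_j}{d\tau}=\frac{\dot u_j}{c},\qquad \frac{d\dot u_j}{d\tau}=-j^2c\,u_j,\qquad \frac{dt}{d\tau}=\frac1c,\qquad j\ge1,
$$
and one of these solutions starts from the given datum. Since $c$ is close to $1$, this solution is global in $t$, and \eqref{unif} gives \eqref{stab}. It is the solution of the Cauchy problem by the uniqueness recalled in the introduction.

The set $\{\hat I_k=0\}$ is closed and invariant, and it does not contain the datum. By \eqref{nonres} the linear flow on $\T^\N$ is minimal, so this set is empty. The map $\ph\mapsto\ph+U(\ph)$ is injective by the Lipschitz bound on $U$. Hence $\ph\mapsto\hat z$ is injective.

Finally we return to the time $t$. Along the orbit of $\ph$ it equals
$$
t(\tau)=\om_0\tau+\varpi(\ph+\om\tau)-\varpi(\ph),
$$
which is strictly increasing, and $\om_0$ is close to $1$. The continuous map $\Xi(\ph):=\ph+\om\,\varpi(\ph)/\om_0$ satisfies $\Xi(\ph+\om\tau)=\Xi(\ph)+\om\,t(\tau)/\om_0$. Its image is closed and invariant under the linear flow, so $\Xi$ is onto. If $\Xi(\ph')=\Xi(\ph)$, then $\ph'=\ph+\om\tau$ for some $\tau$ with $t(\tau)=0$, so $\ph'=\ph$. Therefore $\Xi$ is a homeomorphism of $\T^\N$. Composing the embedding with $\Xi^{-1}$ and with a translation, we obtain the map $\mathcal U$, with frequencies $(\om_j/\om_0)_{j\ge1}$. \qed

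\end{document}
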